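\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\T}{\mathbf T}
\newcommand{\V}{\mathcal V}
\newcommand{\lm}{\lambda}
\newcommand{\VE}{\varepsilon}

\begin{document}

\title{Carleson's theorem for polygons with many sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the maximal partial Fourier integral over all dilates of the regular $N$-gon has norm $O((\log N)^{1+\VE})$ on $L^2(\R^2)$, where Fefferman's theorem on polygonal summation gives $O(\sqrt N)$. A bound by a power of $\log N$ holds on $L^p$ for $2\le p\le4$ and for no larger $p$; this is a maximal form of C\'ordoba's theorem on the polygon multiplier. We also show that the Carleson constant for cubic sums on $\T^d$ is of exact order $\sqrt d$.
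\end{abstract}
\maketitle

\section{Introduction}

Let $P\subset\R^d$ be a convex polytope with the origin in its interior, and put
\[S_\lm f(x)=\int_{\lm P}\widehat f(\xi)e^{2\pi ix\cdot\xi}\,d\xi,\qquad S_*f=\sup_{\lm>0}|S_\lm f|.\]
Fefferman \cite{F1} deduced from the Carleson--Hunt theorem that $S_*$ is bounded on $L^p$ for $1<p<\infty$; see also Sj\"olin \cite{Sj} for cubes and Dabhi \cite{Da} for a variational version. The argument treats one facet at a time. If there are $N$ facets, it gives the bound $C\sqrt N$ on $L^2$ and $C_pN$ on $L^p$.

The true dependence on $N$ matters because of the disc. An $L^2$ bound for regular polygons that was uniform in $N$ would give the almost everywhere convergence of circular sums of $L^2$ functions, a long-standing open problem. For the single multiplier $S_1$ of the regular $N$-gon, C\'ordoba \cite{Co1} proved that the $L^p$ norm is at most a power of $\log N$ when $4/3\le p\le4$. The power was improved by Accomazzo, Di Plinio, Hagelstein, Parissis and Roncal \cite{A}. Some growth is unavoidable when $p\ne2$, by \cite{F2}. Questions on maximal polygon multipliers are discussed in the surveys \cite{La} and \cite{DP}, but we know of no published improvement on $\sqrt N$ for $S_*$.

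We prove here that the maximal operator obeys logarithmic bounds as well. For $\kappa\ge3$, call a convex polygon $P$ \emph{$\kappa$-regular} if
\begin{equation}\label{balls}
B(0,1/\kappa)\subset P\subset B(0,1)
\end{equation}
and all its side lengths and exterior angles are at least $1/\kappa$. The regular $N$-gon $P_N$ inscribed in the unit circle is $N$-regular. A convex polygon around the origin with vertices in $\Z^2\cap B(0,K)$ has a $4K^2$-regular dilate.

\begin{thm}\label{Main}
If $P$ is $\kappa$-regular and $\VE>0$, then
\[\|S_*f\|_{L^2(\R^2)}\le C_\VE(\log\kappa)^{1+\VE}\|f\|_{L^2(\R^2)}.\]
\end{thm}

The Rademacher--Menshov theorem gives the bound $C\log N$ for the supremum over $N$ fixed dilates of $P_N$. Allowing all dilates therefore costs at most a further factor $(\log N)^\VE$. For $p>2$ we have the following.

\begin{thm}\label{Four}
There are absolute constants $b$ and $C$ such that, for $P=P_N$ and $2\le p\le4$,
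\[\|S_*f\|_{L^p(\R^2)}\le C(\log N)^b\|f\|_{L^p(\R^2)}.\]
\end{thm}

This determines the power of $N$ for all the remaining exponents above $2$.

\begin{cor}\label{Large}
If $P=P_N$, $4<p<\infty$ and $\VE>0$, then
\[c_pN^{1-4/p}\le\|S_*\|_{L^p\to L^p}\le C_{p,\VE}N^{1-4/p+\VE}.\]
\end{cor}

Part of the argument works in every dimension. It shows that, up to a small loss, only the local number of facets counts.

\begin{thm}\label{Higher}
Suppose that $P\subset\R^d$ satisfies \eqref{balls} and that no ball of radius $1/\kappa$ meets more than $\mu$ facets. Then $\|S_*\|_{L^2\to L^2}\le C_{d,\VE}\,\mu^{1/2}\kappa^\VE$ for every $\VE>0$.
\end{thm}

On the other hand, $\sqrt N$ is the best bound valid for all polytopes in all dimensions, and the cube attains it.

\begin{thm}\label{Cube}
The norm on $L^2(\T^d)$ of the maximal cubic partial sum operator lies between $\sqrt d/\pi$ and $C\sqrt d$, where $C$ is absolute.
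\end{thm}

We do not decide whether $\kappa$ in Theorem \ref{Main} can be replaced by the number of sides, nor whether the $L^2$ norms for $P_N$ stay bounded. We make no claim for $p<2$.

In \S2 we reduce Theorem \ref{Main} to a thin shell and prove a lemma that turns vector-valued inequalities into maximal ones. The vector-valued inequality that we need, which is where convexity enters, is proved in \S3. Theorem \ref{Four} and its corollary are proved in \S4, and Theorems \ref{Higher} and \ref{Cube} in \S5.

\emph{Notation.} Constants $C$ may change at each occurrence. They may depend on the dimension (except in Theorem \ref{Cube}) and on fixed exponents, but not on $P$, $N$ or $\kappa$. Balls are closed, and the \emph{spectrum} of a function is the support of its Fourier transform. We write $|\cdot|_q$ for the $\ell^q$ norm on $\C^r$, where $r$ is arbitrary, and $\|F\|_{p,q}$ for the $L^p$ norm of $|F|_q$. Vectors are multiplied componentwise. By density we assume that $\widehat f\in C_0^\infty$.

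\section{$L^2$ bounds and a lemma of Rademacher--Menshov type}

Let $P\subset\R^d$ satisfy \eqref{balls} and have facets $\sigma_1,\dots,\sigma_N$. Given an integer $n\ge2$, put
\[\lm_m=2^{m/n},\qquad D_mf=\sup_{\lm_m\le\lm\le\lm_{m+1}}|S_\lm f-S_{\lm_m}f|\qquad(m\in\Z).\]
Note that $\lm_1\le1+1/n$. For every $p\ge1$,
\begin{equation}\label{split}
S_*f\le\sup_m|S_{\lm_m}f|+\Bigl(\sum_m(D_mf)^p\Bigr)^{1/p}.
\end{equation}
The first term satisfies
\begin{equation}\label{coarse}
\bigl\|\sup_m|S_{\lm_m}f|\bigr\|_2\le C(\log\kappa+\log n)\|f\|_2.
\end{equation}
To see this, fix a smooth $\chi$ that equals $1$ on $B(0,1)$ and is supported in $B(0,2)$. The multiplier of $S_{2^k}-\chi(2^{-k}D)$ vanishes unless $2^k/\kappa\le|\xi|\le2^{k+1}$. Plancherel's theorem and the Hardy--Littlewood maximal theorem thus give $\|\sup_k|S_{2^k}f|\|_2\le C(\log\kappa)^{1/2}\|f\|_2$. Also, by the Rademacher--Menshov theorem,
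\[\Bigl\|\max_{kn\le m\le(k+1)n}|S_{\lm_m}f-S_{2^k}f|\Bigr\|_2\le C\log n\,\|S_{2^{k+1}}f-S_{2^k}f\|_2.\]
Squaring and summing in $k$ completes the proof of \eqref{coarse}.

By \eqref{split} with $p=2$, Theorem \ref{Main} follows from the first of the next two results, on taking $q$ close to $2$. The second is the main step in its proof.

\begin{thm}[Shell Estimate]\label{Shell}
If $P$ is a $\kappa$-regular polygon, $n=\lceil\kappa^2\rceil$ and $2<q\le4$, then
\[\|D_mf\|_2\le C(\log\kappa)^{3-4/q}\|S_{\lm_{m+1}}f-S_{\lm_m}f\|_2.\]
\end{thm}

\begin{propn}[Orthogonality in $\ell^q$]\label{Orth}
Let $P$ be a $\kappa$-regular polygon, and let $R_j$ be the smallest rectangle that contains $\sigma_j+B(0,2\kappa^{-2})$ and has a side parallel to $\sigma_j$. If $F_j\in L^2(\R^2;\C^r)$ has spectrum in $R_j$ and $2\le q\le4$, then
\[\Bigl\|\sum_jF_j\Bigr\|_{2,q}\le C(\log\kappa)^{2-4/q}\Bigl(\sum_j\|F_j\|_{2,q}^2\Bigr)^{1/2},\]
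with $C$ independent of $r$.
\end{propn}

The one-dimensional input is the variational form of Carleson's theorem. For a family $(a_\lm)$ of complex numbers and an interval $I$, let
\[V^q(a_\lm:\lm\in I)=\sup\Bigl(\sum_k|a_{t_{k+1}}-a_{t_k}|^q\Bigr)^{1/q},\]
the supremum being over finite increasing sequences in $I$.

\begin{thm}[Oberlin--Seeger--Tao--Thiele--Wright \cite{O}]\label{VC}
For $q>2$, the operator
\[\V^qg(x)=V^q\Bigl(\int_{-\infty}^\lm\widehat g(\xi)e^{2\pi ix\xi}\,d\xi:\lm\in\R\Bigr)\]
is bounded on $L^2(\R)$.
\end{thm}

Let $\V_j^q$ denote $\V^q$ acting on the lines normal to $\sigma_j$. For $g\in L^2(\R^d)$, let $g_j$ be the Fourier restriction of $g$ to the cone over $\sigma_j$. Inside this cone $\lm P$ coincides with a half-space parallel to $\sigma_j$. Hence, for $q>2$,
\begin{equation}\label{side}
V^q(S_\lm g_j:\lm>0)\le\V_j^qg_j,\qquad\|\V_j^qg_j\|_2\le C\|g_j\|_2.
\end{equation}

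To add these estimates over $j$ we use the following lemma. The idea of controlling the supremum of a sum of frequency pieces by the variation of the pieces is due to Bourgain \cite{Bo}; see also \cite{NOT}.

\begin{lem}\label{RM}
Let $2\le p\le q\le4$ and $0<\delta\le1/2$, and let $\theta_1,\dots,\theta_J$ be closed subsets of $B(0,2)\subset\R^d$. Suppose that
\begin{equation}\label{hyp}
\Bigl\|\sum_jF_j\Bigr\|_{p,q}\le A\Bigl\|\Bigl(\sum_j|F_j|_q^2\Bigr)^{1/2}\Bigr\|_p
\end{equation}
for every $r$ and all Schwartz functions $F_j:\R^d\to\C^r$ with spectrum in $\theta_j+B(0,\delta)$.

For $\lm$ in a compact interval $I$, let $X^j_\lm$ have a bounded Fourier transform supported in $\theta_j$. Assume that $X_\lm^j(x)$ is continuous in $\lm$ and vanishes at the left endpoint of $I$. Then
\[\Bigl\|\sup_{\lm\in I}\Bigl|\sum_jX^j_\lm\Bigr|\Bigr\|_p\le CA\log(1/\delta)\|G\|_p,\qquad G^2=\sum_jV^q(X^j_\lm:\lm\in I)^2.\]
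\end{lem}

\begin{proof}
By continuity and monotone convergence, we may restrict $\lm$ to a finite set $\Lambda$ that contains the left endpoint of $I$. Fix a Schwartz function $\phi$ with spectrum in $B(0,1)$ and $|\phi|\ge1$ on $[0,1]^d$. Tile $\R^d$ by cubes $Q=x_Q+[0,1/\delta]^d$, and put $\phi_Q(x)=\phi(\delta(x-x_Q))$. Fix $Q$ and write
\[u_\lm=\phi_Q\sum_jX_\lm^j,\qquad M=A\|\phi_QG\|_p.\]
We may assume that $0<M<\infty$.

Given any $t_0<\dots<t_r$ in $\Lambda$, let $U=(u_{t_{k+1}}-u_{t_k})_{0\le k<r}$. Applying \eqref{hyp} to $F_j=\phi_Q\,(X^j_{t_{k+1}}-X^j_{t_k})_k$ gives
\begin{equation}\label{incr}
\|U\|_{p,q}\le M.
\end{equation}
Since $U$ has spectrum in $B(0,3)$, it is reproduced by convolution with a fixed Schwartz function. Two applications of Young's inequality, the second using $p\le q$, now give
\begin{equation}\label{bern}
\sum_k\|u_{t_{k+1}}-u_{t_k}\|_\infty^q\le C\|U\|_{q,q}^q\le C\|U\|_{p,q}^q\le CM^q.
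\end{equation}

We next choose a particular sequence, which depends on $Q$. Let $t_0=\min\Lambda$, and let $t_{k+1}$ be the first element of $\Lambda$ after $t_k$ for which $\|u_{t_{k+1}}-u_{t_k}\|_\infty>\delta^dM$. By \eqref{bern}, the process stops at some $t_r$ with $r\le C\delta^{-dq}$. Every $u_\lm$ is then uniformly within $\delta^dM$ of some $u_{t_k}$.

We have $u_{t_0}=0$, and each interval $[0,k)$ is a disjoint union of dyadic intervals of distinct lengths. Therefore
\[\max_k|u_{t_k}|\le\sum_{1\le2^l\le r}\Bigl(\sum_{1\le i\le r/2^l}|u_{t_{i2^l}}-u_{t_{(i-1)2^l}}|^q\Bigr)^{1/q}.\]
By \eqref{incr}, each of the $O(\log(1/\delta))$ terms on the right has $L^p$ norm at most $M$. Since $|Q|^{1/p}\delta^d\le1$, we conclude that
\[\Bigl\|\max_{\lm\in\Lambda}\Bigl|\sum_jX_\lm^j\Bigr|\Bigr\|_{L^p(Q)}\le CA\log(1/\delta)\|\phi_QG\|_p.\]
It remains to sum the $p$th powers over $Q$, using $\sum_Q|\phi_Q|^p\le C$.
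\end{proof}

\section{The proofs of Proposition \ref{Orth} and Theorem \ref{Shell}}

We need a known reverse square function estimate for congruent rectangles, and include its proof.

\begin{lem}\label{Rect}
Let $\omega\subset\R^2$ be a rectangle centred at the origin, and let $H_\nu\in L^1(\R^2;\C^r)$ be finitely many functions with spectra in $\zeta_\nu+\omega$. If no point lies in more than $K$ of the sets $\zeta_\nu+2\omega$, then
\[\Bigl\|\sum_\nu H_\nu\Bigr\|_{1,2}\le CK^{1/2}\Bigl\|\Bigl(\sum_\nu|H_\nu|_2^2\Bigr)^{1/2}\Bigr\|_1.\]
\end{lem}

\begin{proof}
After a linear change of variables, $\omega=[-1,1]^2$. Take unit squares $Q$ and functions $\phi_Q$ as in the previous proof. The vector-valued function $W_Q=(e^{-2\pi i\zeta_\nu\cdot x}\phi_QH_\nu)_\nu$ has spectrum in $2\omega$. The Cauchy--Schwarz inequality, Plancherel's theorem and Young's inequality give, in turn,
\[\int_Q\Bigl|\sum_\nu H_\nu\Bigr|_2\le\Bigl\|\sum_\nu\phi_QH_\nu\Bigr\|_{2,2}\le K^{1/2}\|W_Q\|_{2,2}\le CK^{1/2}\|W_Q\|_{1,2}.\]
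Now sum over $Q$.
\end{proof}

The next proof combines the biorthogonality used by Fefferman \cite{F3} and C\'ordoba \cite{Co1} with a Whitney decomposition as in \cite{TVV}. The decomposition makes the relevant rectangles congruent, so that biorthogonality can be used in $L^1$.

\begin{proof}[Proof of Proposition \ref{Orth}]
Orient $\partial P$ positively and let $\alpha_j$ be the angle giving the direction of $\sigma_j$. Divide the sides into $13$ classes, in each of which $\alpha_j$ lies in an interval of length $1/2$. It suffices to treat one class, and after a rotation we have $\alpha_j\in[0,1/2)$. The sides then lie on the graph of a convex function. Their projections to the first axis do not overlap and have length at least $|\sigma_j|/2\ge1/(2\kappa)$. Since
\[R_j\subset\sigma_j+B(0,3\kappa^{-2}),\]
the $R_j$ have bounded overlap. This proves the case $q=2$.

Now let $q=4$. Divide the sides further into $O(\log\kappa)$ families, in each of which $\ell\le|\sigma_j|<2\ell$ for some $\ell\ge1/\kappa$. By the Cauchy--Schwarz inequality, it is enough to prove for one family that
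\begin{equation}\label{family}
\Bigl\|\sum_jF_j\Bigr\|_{2,4}^2\le C\log\kappa\sum_j\|F_j\|_{2,4}^2.
\end{equation}

For dyadic intervals $I,I'\subset[0,1/2)$ of equal length $s$, write $I\sim I'$ if they are not adjacent but their parents are distinct and adjacent. Each ordered pair $(\alpha_i,\alpha_j)$ with $i\ne j$ lies in exactly one product $I\times I'$ with $I\sim I'$. Since $1/\kappa\le|\alpha_i-\alpha_j|\le4s$, only $O(\log\kappa)$ values of $s$ occur, all at least $1/(4\kappa)$. Put $F_I=\sum_{\alpha_j\in I}F_j$. Expanding the square and using $|F|_4^2=|F^2|_2$, we obtain
\begin{equation}\label{whit}
\Bigl\|\sum_jF_j\Bigr\|_{2,4}^2\le\sum_j\|F_j\|_{2,4}^2+\sum_{I\sim I'}\|F_IF_{I'}\|_{1,2}.
\end{equation}

Fix $I\sim I'$ and rotate again, so that $I\cup I'\subset[0,4s]\subset[0,1/2]$. Let $c_j$ be the midpoint of $\sigma_j$, and let
\[\omega=[-32\ell,32\ell]\times[-32\ell s,32\ell s].\]
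Because $\kappa^{-2}\le4\ell s$, we have $R_j\subset c_j+\frac12\omega$ whenever $\alpha_j\in I\cup I'$. Thus each term $F_iF_j$ of $F_IF_{I'}$ has spectrum in $c_i+c_j+\omega$.

We claim that the sets $c_i+c_j+2\omega$, with $\alpha_i\in I$ and $\alpha_j\in I'$, have bounded overlap. Suppose that the sets belonging to $(i,j)$ and $(i',j')$ meet. By convexity, the direction of a chord lies between the directions of the sides at its ends. Hence
\[c_i-c_{i'}=a(1,\tan\alpha),\qquad c_j-c_{j'}=a'(1,\tan\alpha')\]
for some real $a,a'$ and some $\alpha\in I$, $\alpha'\in I'$. The sum of these two vectors lies in $4\omega$, so
\[|a+a'|\le C\ell,\qquad|a\tan\alpha+a'\tan\alpha'|\le C\ell s.\]
Since $\tan\alpha'\le Cs$ and $|\tan\alpha-\tan\alpha'|\ge s$, it follows that $|a|+|a'|\le C\ell$. The first coordinates of the midpoints are $\ell/2$-separated. So for given $(i,j)$ there are $O(1)$ possible pairs $(i',j')$, which proves the claim.

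By Lemma \ref{Rect} and the inequality $|F_iF_j|_2\le|F_i|_4|F_j|_4$,
\[\|F_IF_{I'}\|_{1,2}\le C\int\Bigl(\sum_{\alpha_i\in I}|F_i|_4^2\Bigr)^{1/2}\Bigl(\sum_{\alpha_j\in I'}|F_j|_4^2\Bigr)^{1/2}\le C\sum_{\alpha_j\in I\cup I'}\|F_j\|_{2,4}^2.\]
Each $I$ is related to at most three intervals $I'$. Each value of $s$ therefore contributes at most $C\sum_j\|F_j\|_{2,4}^2$ to \eqref{whit}. This gives \eqref{family}, and with it the case $q=4$.

Finally, the Fourier projection onto a rectangle is bounded on $L^2(\ell^4)$ with an absolute constant, because the Hilbert transform is. Hence the map
\[(F_j)\mapsto\sum_j\mathbf 1_{R_j}(D)F_j\]
from $\ell^2(L^2(\ell^q))$ to $L^2(\ell^q)$ has norm at most $C$ for $q=2$ and at most $C\log\kappa$ for $q=4$. Complex interpolation gives the intermediate cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Shell}]
By scaling, we may take $m=0$. Let $g=S_{\lm_1}f-S_1f$ and $\delta=1/n\le\kappa^{-2}$. For $1\le\lm\le\lm_1$, the function
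\begin{equation}\label{pieces}
X_\lm^j=S_\lm f_j-S_1f_j=S_\lm g_j
\end{equation}
has spectrum in $\theta_j=\sigma_j+B(0,\delta)$, and $\theta_j+B(0,\delta)\subset R_j$. By Proposition \ref{Orth}, hypothesis \eqref{hyp} holds with $p=2$ and $A=C(\log\kappa)^{2-4/q}$. By \eqref{side},
\[\|G\|_2^2\le C\sum_j\|g_j\|_2^2=C\|g\|_2^2.\]
Lemma \ref{RM} now gives the result.
\end{proof}

\section{Estimates in $L^4$ and beyond}

In this section $P=P_N$, $\kappa=N$ and $n=N^2$. We may assume that $N$ is large. By Theorem \ref{Main} and interpolation, it suffices to prove Theorem \ref{Four} for $p=4$. We use four published results.

\begin{enumerate}
\item[(a)] (Fefferman \cite{F3}, C\'ordoba \cite{Co1,Co2}.) If scalar functions $F_j$ have spectra in $\sigma_j+B(0,2N^{-2})$, then $\|\sum_jF_j\|_4\le C\|(\sum_j|F_j|^2)^{1/2}\|_4$. Moreover, the projections onto the $N$ equal sectors satisfy
\[\Bigl\|\Bigl(\sum_j|f_j|^2\Bigr)^{1/2}\Bigr\|_4\le C(\log N)^C\|f\|_4.\]

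\item[(b)] (Carbery \cite{Cb}.) If $\Phi$ is a fixed smooth function supported in $[-1,1]$ and $0<\delta\le1/2$, then
\[\Bigl\|\sup_{t>0}\bigl|\Phi\bigl(\delta^{-1}(|D|/t-1)\bigr)f\bigr|\Bigr\|_4\le C(\log(1/\delta))^C\|f\|_4.\]

\item[(c)] (Katz \cite{Kz}.) The supremum $M_N$ of the one-dimensional Hardy--Littlewood maximal operators in any $N$ directions has norm at most $C\log N$ on $L^2(\R^2)$.

\item[(d)] (Di Plinio, Do and Uraltsev \cite{DDU}.) Write $\langle g\rangle_{I,u}=(|I|^{-1}\int_I|g|^u)^{1/u}$. For $g,h\in C_0^\infty(\R)$ there is a family $\mathcal S$ of intervals, having pairwise disjoint subsets $E_I\subset I$ with $|E_I|\ge c|I|$, such that
\[\Bigl|\int h\,\V^4g\Bigr|\le C\sum_{I\in\mathcal S}|I|\langle g\rangle_{I,3/2}\langle h\rangle_{I,1}.\]
\end{enumerate}

\begin{lem}\label{Vec}
We have $\bigl\|\bigl(\sum_j(\V_j^4f_j)^2\bigr)^{1/2}\bigr\|_4\le C(\log N)^C\|f\|_4$.
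\end{lem}

\begin{proof}
Let $s=1+1/\log N$, and let $u<2$ be the exponent conjugate to $2s$. On the line, write $M^{(u)}g=(M|g|^u)^{1/u}$, where $M$ is the uncentred maximal operator. For $g,h,w\in C_0^\infty(\R)$ with $w\ge0$, H\"older's inequality gives
\[\langle g\rangle_{I,3/2}\langle hw\rangle_{I,1}\le\langle g\rangle_{I,3/2}\langle w\rangle_{I,s}^{1/2}\langle hw^{1/2}\rangle_{I,u}\le\bigl\langle g(M^{(s)}w)^{1/2}\bigr\rangle_{I,3/2}\langle hw^{1/2}\rangle_{I,u}.\]
So (d) implies
\[\Bigl|\int hw\,\V^4g\Bigr|\le C\int M^{(3/2)}\bigl(g(M^{(s)}w)^{1/2}\bigr)\,M^{(u)}(hw^{1/2}).\]
The $L^2$ norm of $M^{(u)}$ is at most $C\log N$, since $2/u=2-1/s$. By duality,
\begin{equation}\label{weight}
\int(\V^4g)^2w\le C(\log N)^2\int|g|^2M^{(s)}w.
\end{equation}
This extends to all $g\in L^2(\R)$ by Theorem \ref{VC}, as both weights are bounded.

Now take $0\le w\in C_0^\infty(\R^2)$ with $\|w\|_2=1$. Applying \eqref{weight} on the lines normal to each $\sigma_j$, we get
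\[\int\sum_j(\V^4_jf_j)^2w\le C(\log N)^2\Bigl\|\sum_j|f_j|^2\Bigr\|_2\,\|M_N(w^s)\|_{2/s}^{1/s}.\]
Interpolation between (c) and the trivial bound $CN$ on $L^{3/2}$ shows that the norm of $M_N$ on $L^{2/s}$ is at most $CN^{3(s-1)}\log N\le C\log N$. The lemma follows from the second part of (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Four}]
We begin with the second term of \eqref{split}. Apply the first part of (a) to each component and then use Minkowski's inequality. This shows that \eqref{hyp} holds with $p=q=4$, $\delta=N^{-2}$, $\theta_j=\sigma_j+B(0,\delta)$ and $A=C$. Lemma \ref{RM}, applied to the functions \eqref{pieces} and rescaled, gives
\[\|D_mf\|_4^4\le C(\log N)^4\int\Bigl(\sum_jW_{j,m}^2\Bigr)^2,\qquad W_{j,m}=V^4(S_\lm f_j:\lm_m\le\lm\le\lm_{m+1}).\]
Concatenating sequences shows that $\sum_mW_{j,m}^4\le(\V_j^4f_j)^4$. Hence, by Minkowski's inequality and Lemma \ref{Vec},
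\begin{equation}\label{fine4}
\sum_m\|D_mf\|_4^4\le C(\log N)^4\int\Bigl(\sum_j(\V_j^4f_j)^2\Bigr)^2\le C(\log N)^C\|f\|_4^4.
\end{equation}

For the first term of \eqref{split} we compare the polygon with a smoothed disc. Fix a smooth $\beta$ that equals $1$ on $(-\infty,-1/2]$ and $0$ on $[0,\infty)$. Let $L$ be the least integer with $2^L\ge N^2$, and let $B_t$ be the operator with multiplier $\beta(2^L(|\xi|/t-1))$. With $\Phi(y)=\beta(y)-\beta(y/2)$ we have
\[\beta(2^Ly)=\beta(y)+\sum_{k=1}^L\Phi(2^ky).\]
The term $\beta(y)$ gives an approximate identity, and (b) applies to the others. Thus
\begin{equation}\label{disc}
\bigl\|\sup_t|B_tf|\bigr\|_4\le C(\log N)^C\|f\|_4.
\end{equation}

Take $t_m=\lm_m\cos(\pi/N)$. The multiplier of $B_{t_m}$ is supported in $\lm_mP$. It equals $1$ on $\lm_{m-10}P$, because $2^{-10/N^2}\le(1-\frac12N^{-2})\cos(\pi/N)$ for large $N$. Consequently
\[S_{\lm_m}=B_{t_m}+(\mathrm{Id}-B_{t_m})(S_{\lm_m}-S_{\lm_{m-10}}).\]
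Since $|S_{\lm_m}f-S_{\lm_{m-10}}f|\le D_{m-10}f+\dots+D_{m-1}f$, estimate \eqref{disc} yields
\[\bigl\|\sup_m|S_{\lm_m}f|\bigr\|_4\le C(\log N)^C\Bigl(\|f\|_4+\Bigl(\sum_m\|D_mf\|_4^4\Bigr)^{1/4}\Bigr).\]
Together with \eqref{split} and \eqref{fine4}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Large}]
For the upper bound, interpolate between Theorem \ref{Four} and Fefferman's bound $C_rN$ on $L^r$, with $r$ large.

The lower bound already holds for $S_1$, by the usual kernel test. Let $K$ be the kernel of $S_1$. By duality, and by applying $S_1$ to a fixed Schwartz function whose Fourier transform is $1$ on the unit disc, we have $\|S_1\|_{L^p\to L^p}\ge c\|K\|_{p'}$. The average of $K$ over rotations is an average of the kernels of discs with radii $t\in[\cos(\pi/N),1]$. For large $|x|$ these kernels equal
\[\pi^{-1}t^{1/2}|x|^{-3/2}\cos(2\pi t|x|-3\pi/4)+O(|x|^{-5/2}).\]
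If $c_0>0$ is small and $c_0N^2\le|x|\le2c_0N^2$, then $2\pi t|x|$ is within $1/10$ of $2\pi|x|$ for all such $t$. Integrating over this annulus gives $\|K\|_{p'}\ge cN^{4/p'-3}=cN^{1-4/p}$.
\end{proof}

\section{Estimates in higher dimensions}

For Theorem \ref{Higher} we decompose the shell into small cubes, in place of facets.

\begin{proof}[Proof of Theorem \ref{Higher}]
Let $n=\lceil4\kappa\sqrt d\,\rceil$, $\delta=1/n$, $2<q\le4$ and $g=S_{\lm_1}f-S_1f$. Let $\theta_1,\dots,\theta_J$ be the cubes of a grid of side $\delta$ that meet the shell $\lm_1P\setminus P$. Then $J\le C\kappa^d$. Put $g^\nu=\mathbf 1_{\theta_\nu}(D)g$ and $X^\nu_\lm=S_\lm g^\nu$ for $1\le\lm\le\lm_1$.

A point of the shell that lies in the cone over $\sigma_j$ is within $\delta$ of $\sigma_j$. So if $(g^\nu)_j\ne0$, then $\sigma_j$ meets the ball of radius $1/\kappa$ about the centre of $\theta_\nu$. This happens for at most $\mu$ values of $j$, and \eqref{side} gives
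\[\|V^q(X_\lm^\nu:1\le\lm\le\lm_1)\|_2\le C\mu^{1/2}\|g^\nu\|_2.\]

Consider the inequality \eqref{hyp} with $p=2$, for functions with spectra in the tripled cubes. It holds with $A=C$ for $\ell^2$, by bounded overlap, and with $A=J^{1/2}$ for $\ell^4$, by the triangle inequality. Interpolating as in \S3, we obtain it for $\ell^q$ with $A=CJ^{1-2/q}$. Lemma \ref{RM} then gives
\[\|D_0f\|_2\le C\mu^{1/2}\kappa^{d(1-2/q)}\log\kappa\,\|g\|_2.\]
Take $q$ close to $2$, rescale to treat every $D_m$, and use \eqref{split} and \eqref{coarse}.
\end{proof}

The lower bound for cubes uses a system of functions supported on a binary tree of sets. Karagulyan \cite{Ka} used such systems for directional Hilbert transforms. Here each level of the tree is given its own variable.

\begin{proof}[Proof of Theorem \ref{Cube}]
Write $s_nf=\sum_{|k|_\infty\le n}\widehat f(k)e^{2\pi ik\cdot x}$. Split $f$ into $d$ orthogonal parts, according to the first coordinate of $k$ at which $|k|_\infty$ is attained. On each part $s_n$ acts as a partial sum in one variable. The upper bound follows from the Carleson--Hunt theorem and the Cauchy--Schwarz inequality.

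For the lower bound, give each binary word $w$ of length $j<d$, and each binary word $z$ of length $d$, the labels
\[a(w)=\sum_{i\le j}w_i2^{d-i}+2^{d-j-1},\qquad n(z)=\sum_{i\le d}z_i2^{d-i}.\]
The $a(w)$ are distinct positive integers. If $w$ is the prefix of $z$ of length $j$, then $a(w)\le n(z)$ if and only if $z_{j+1}=1$.

Fix $\eta>0$ and put $E_\emptyset=\T^d$. Suppose that $w$ has length $j<d$, and that a set $E_w$ depending only on $x_1,\dots,x_j$ has been defined. Choose a trigonometric polynomial $p_w$ in these variables with $\||p_w|-\mathbf 1_{E_w}\|_2\le\eta$. Multiplying it by a character, we may assume that all coordinates of all its frequencies are at most $0$. Set
\[h_w=p_w\,e^{2\pi ia(w)x_{j+1}},\qquad E_{w1}=E_w\cap\{\operatorname{Re}h_w>0\},\qquad E_{w0}=E_w\setminus E_{w1}.\]
The sets $E_w$ with $w$ of any given length partition $\T^d$.

Let $f=e^{2\pi iR(x_1+\dots+x_d)}\sum_wh_w$, where the integer $R$ is so large that all the frequencies which occur have nonnegative coordinates. Every frequency $k$ that comes from $h_w$ then has $|k|_\infty=R+a(w)$. Hence
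\[|s_{R+n}f|=\Bigl|\sum_{a(w)\le n}h_w\Bigr|,\qquad\|f\|_2^2=\sum_w\|p_w\|_2^2,\]
and $\|f\|_2^2\to d$ as $\eta\to0$.

For $x\in E_z$ choose $n=n(z)$. Among the words $w$ with $x\in E_w$, those with $a(w)\le n$ are exactly those with $\operatorname{Re}h_w(x)>0$. It follows that
\[\sup_n|s_nf|\ge\sum_w\mathbf 1_{E_w}(\operatorname{Re}h_w)_+-\sum_w\mathbf 1_{\T^d\setminus E_w}|h_w|.\]
If $w$ has length $j$, integrating first in $x_{j+1}$ gives
\[\int_{E_w}(\operatorname{Re}h_w)_+=\frac1\pi\int_{E_w}|p_w|\ge\frac{|E_w|-\eta}\pi.\]
Each term of the second sum has integral at most $\eta$. Therefore
\[\bigl\|\sup_n|s_nf|\bigr\|_2\ge\bigl\|\sup_n|s_nf|\bigr\|_1\ge d/\pi-2^{d+1}\eta.\]
Letting $\eta\to0$ gives the lower bound $\sqrt d/\pi$.
\end{proof}

\end{document}
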